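# Furstenberg's density theorem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q_1,\dots,q_r\ge2$ be pairwise coprime. We prove that the points $q_1^{n_1}\cdots q_r^{n_r}x$ are dense in $\mathbb T^k$ for every totally irrational $x$ if and only if $r\ge k+1$. We also prove that three multipliers suffice in every dimension, unless $x$ satisfies an explicit Diophantine condition at all large scales. In particular, the multiples $2^a3^b5^cx$ are dense for every totally irrational algebraic vector $x$.

## 1. Introduction

Fix pairwise coprime integers $q_1,\dots,q_r\ge 2$ with product $Q$. Let $\Lambda\ni1$ be the multiplicative semigroup, and $\Gamma$ the group, that they generate. Write $\mathbb T=\mathbb R/\mathbb Z$, and $\|\cdot\|$ for the distance to the nearest integer. A point $x\in\mathbb T^k$ is *totally irrational* if $a\cdot x\neq0$ for all nonzero $a\in\mathbb Z^k$. The letters $F,F'$ denote finite subsets of $\mathbb Z^k\setminus\{0\}$. We ask when $\Lambda x$ is dense in $\mathbb T^k$.

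### Previous results

For $k=1$ and $r\ge2$, Furstenberg [F] proved that every irrational point has a dense orbit. Berend's extension to tori [B] needs irreducibility, which fails for scalar multiplication when $k\geq 2$. Meiri and Peres [MP] showed that closed $\times2,\times3$-invariant subsets of $\mathbb T^k$ have integer Hausdorff dimension. Maucourant [M] constructed totally irrational points with non-dense orbit for $k\ge 2r$.

Lindenstrauss and Wang [LW] classified the two-fold topological self-joinings of Cartan actions of rank at least 3. They announced the analogue for three coprime integers acting on $\mathbb T^2$. Yu [Y] proved that totally irrational points of $\mathbb T^2$ have dense orbits under $2,3,5$. He left open what happens in dimensions $3,4,5$, and whether $2,3$ suffice in dimension 2. See [L] for a survey.

For $k\ge3$, we know of no earlier theorem giving density of all totally irrational orbits for any finitely generated semigroup of integers.

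### New results

**Theorem 1.** *The orbit $\Lambda x$ is dense for every totally irrational $x\in\mathbb T^k$ if and only if $r\ge k+1$.*

In particular, both of Yu's questions have negative answers. (We recall that an example in $\mathbb T^2$, due to Furstenberg and Weiss, is reported in [MP], so we claim no priority for $k=r=2$.)

In the next theorem the number of multipliers does not grow with $k$.

**Theorem 2.** *Let $\Sigma\subset\Lambda$ be a semigroup containing $1$ and three multiplicatively independent integers. For all $k\geq1$ and $\varepsilon>0$ there are $F$, $c>0$ and $T_0$ with the following property. If $\Sigma x$ is not $\varepsilon$-dense in $\mathbb T^k$, then for every $T\ge T_0$,*
$$\|t\,a\cdot x\|<T^{-c}\quad\text{for some } a\in F,\ t\in\Lambda,\ t\le T. \tag{1}$$

Taking the $q_i$ to be primes, this applies to any three multiplicatively independent integers.

**Corollary.** *Let $\Sigma$ be as in Theorem 2, and let $k$ be arbitrary.*

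(a) *If $1,x_1,\dots,x_k$ are real algebraic numbers, linearly independent over $\mathbb Q$, then $\Sigma x$ is dense in $\mathbb T^k$.*

(b) *The torsion points of order coprime to $Q$ whose $\Sigma$-orbits are not $\varepsilon$-dense lie in finitely many proper closed subgroups.*

(c) *If $r\ge3$, every $\Lambda$-invariant probability measure on $\mathbb T^k$ that gives no mass to proper closed subgroups has full support.*

No entropy hypothesis is made in (c).

Let $X$ be the solenoid obtained as the inverse limit of $\mathbb T$ under multiplication by $Q$. The group $\Gamma$ acts diagonally on $X^k$.

**Theorem 3.** *Let $r\ge3$, and let $Y\subsetneq X^k$ be closed and $\Gamma$-invariant.*

(i) *There are $F$ and $\alpha<1$ with the following property. For every neighbourhood $U$ of $\bigcup_{a\in F}\ker a$, every $x\in Y$ and every $R\ge1$, all but $O_U(R^\alpha)$ of the $n\in\mathbb Z^r\cap[-R,R]^r$ satisfy $q_1^{n_1}\cdots q_r^{n_r}x\in U$.*

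(ii) *If $k<r$, then $Y$ is a finite union of translates of closed subgroups by torsion points.*

In the rank two example of [LW], the orbit closure consists of the orbit and finitely many subgroups. Much worse behaviour occurs in every rank, and $R^\alpha$ in (i) cannot be replaced by a constant.

**Theorem 4.** *For every $r\ge2$ there are $k$ and $x\in X^k$ such that $\overline{\Gamma x}\ne X^k$, but $\overline{\Gamma x}$ is not contained in any countable union of cosets of proper closed subgroups.*

Our constants are ineffective. We do not prove Theorem 2 for two multipliers.

### Method

The key idea of [LW] is that in rank at least 3, the kernel of a Lyapunov exponent still has rank at least 2. One can therefore move a base point freely while keeping the size of a small displacement fixed. A recurrence lemma keeps the base point away from the known homogeneous pieces.

Here that kernel becomes the wall $\{s\in\Sigma:s\asymp T\}$. In [LW] the set to be avoided is finite. For us it is a union of intersecting subtori, and we obtain recurrence from a packing inequality (§§2–3).

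In §4 we use difference sets as in [F, BLMV], and a mean square estimate in the spirit of [H, BLMV]. The covering argument of §6 is related to McMullen's [Mc]. The examples in §§7–8 iterate the homoclinic construction of [LW], in the manner of Khintchine's construction of singular vectors.

All norms on real vector spaces are sup norms, and $e(t)=e^{2\pi it}$. Implied constants may always depend on $\Lambda$ and $\Sigma$.

## 2. A packing inequality

Let $S$ be the set of primes dividing $Q$. For a nonzero integer $y$ write $|y|=[y]\,y^*$, where $[y]$ is composed of primes in $S$ and $y^*$ is coprime to $Q$. We use the following consequence of the Subspace Theorem.

**Theorem (Evertse [E, Corollary 1]).** *Let $y_1,\dots,y_n$ be nonzero integers with greatest common divisor $1$, with sum $0$, and with no vanishing proper nonempty subsum. Then for every $\epsilon>0$,*
$$y_1^*\cdots y_n^*\gg_{n,S,\epsilon}(\max_j|y_j|)^{1-\epsilon}.$$

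**Lemma 2.1.** *For every $N$ there is $C_N$ with the following property. Let $\theta\in\mathbb R$, and let $u_j/s_j$ $(1\le j\le N)$ be distinct rationals with $u_j\in\mathbb Z$ and $s_j\in\Lambda$. Suppose that*
$$d_j\ge0,\qquad |s_j\theta-u_j|\le e^{-d_j},\qquad s_je^{d_j}\le e^D.$$
*Then $\sum_j d_j\le 2D+C_N$.*

*Proof.* Assume $N\ge2$ and put $\epsilon=N^{-2}$. Implied constants may depend on $N$. For $J\subset\{1,\dots,N\}$ with $|J|\ge2$, let $g_J=\gcd(s_j:j\in J)$, and let $i(J)\in J$ maximize $s_je^{d_j}$. Put
$$h(J)=\log\frac{s_{i(J)}}{g_J}-\sum_{j\in J\setminus\{i(J)\}}d_j,\qquad \tau=\min_J\frac{h(J)}{|J|-1}.$$
The full index set gives $\sum d_j\le D-(N-1)\tau$. So it suffices to prove $\tau\ge-N\epsilon D-O(1)$, and we may assume $\tau\le0$.

Let $J$ attain the minimum, and let $n=|J|$. Give the lattice $\{c\in\mathbb Z^J:\sum c_js_j=0\}$ the norm $|c|_*=\max|c_j|e^{-d_j}$, and let $\mu_1\le\dots\le\mu_{n-1}$ be its successive minima. Deleting the coordinate $i(J)$ changes the norm by a factor at most $N$. It maps the lattice onto a sublattice of $\mathbb Z^{n-1}$ of index $s_{i(J)}/g_J$. Minkowski's second theorem therefore gives
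$$\mu_1\cdots\mu_{n-1}\ll e^{h(J)}=e^{(n-1)\tau}. \tag{2}$$
In particular $\mu_1\ll1$.

Take a shortest nonzero vector, and pass to a minimal vanishing subsum. We obtain a primitive vector $c$ with $|c|_*\le\mu_1$ and support $J'$, such that $\sum_{J'}c_js_j$ vanishes but no proper nonempty subsum does. The number $g=\gcd(c_js_j:j\in J')$ is composed of primes in $S$, and $g\le g_{J'}\prod_{J'}[c_j]$.

Apply Evertse's theorem to $y_j=c_js_j/g$, noting that $|y_j|\ll e^D$. With $i=i(J')$ we get
$$\frac{|c_i|s_i}{g_{J'}\prod_{J'}[c_j]}\le\max|y_j|\ll e^{\epsilon D}\prod_{J'}c_j^*.$$
Thus $s_i/g_{J'}\ll e^{\epsilon D}\prod_{j\in J'\setminus\{i\}}|c_j|$, and so $e^{h(J')}\ll e^{\epsilon D}\mu_1^{|J'|-1}$. Hence $\mu_1\gg e^{\tau-\epsilon D}$, and (2) yields
$$\mu_{n-1}\ll e^{\tau+N\epsilon D}.$$

Finally, a lattice vector with $|c|_*<1/N$ satisfies
$$\Big|\sum c_ju_j\Big|=\Big|\sum c_j(u_j-s_j\theta)\Big|<1,$$
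so $\sum c_ju_j=0$. If there were $n-1$ independent such vectors, $(u_j)_{j\in J}$ would be proportional to $(s_j)_{j\in J}$. The rationals are distinct, so $\mu_{n-1}\ge1/N$. This gives the bound on $\tau$. ∎

## 3. Recurrence along a wall

Give $\Lambda$ the metric
$$\operatorname{dist}\Big(\prod q_i^{n_i},\prod q_i^{m_i}\Big)=\sum|n_i-m_i|\log q_i.$$
Let $\theta\in\mathbb T$, and lift it to $\mathbb R$. Call $\sigma\in\Lambda$ an *obstacle* for $\theta$ if $\|\sigma\theta\|<1/2$ and no $q_i$ divides both $\sigma$ and the integer $u$ nearest to $\sigma\theta$. Its *depth* is $d(\sigma)=-\log\|\sigma\theta\|$.

Cancelling common factors $q_i$ shows:

**(O1)** If $s\in\Lambda$ and $\|s\theta\|<1/2$, then $s=t'\sigma$, where $t'\in\Lambda$, $\sigma$ is an obstacle, and $\|\sigma\theta\|=\|s\theta\|/t'$.

Distinct obstacles give distinct fractions $u/\sigma$. Indeed, suppose $u/\sigma=u'/\sigma'$ and put $g=\gcd(\sigma,\sigma')$. Then $\sigma/g\in\Lambda$ divides $u$, so $\sigma=g$. Likewise $\sigma'=g$.

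**(O2)** For $K\ge1$ and $\rho\ge\rho_0(K)$, a ball of radius $K\rho$ contains $O(K)$ obstacles of depth at least $\rho$, uniformly in $\theta$.

To see this, suppose there are $N=\lceil4rK\rceil+3$ such obstacles $\sigma_j$, with greatest common divisor $g$. Apply Lemma 2.1 to $g\theta$, with $s_j=\sigma_j/g$, $d_j=\rho$ and $D=(2rK+1)\rho$. It gives $\rho\le C_N$.

Fix multiplicatively independent $p_1,p_2,p_3\in\Sigma$. A *$(T,L,\eta)$-set* is a $T/L$-separated subset of $\Sigma\cap[T,p_1T)$ with at least $L^{1-\eta}$ elements.

**Proposition 3.1.** *Given $m\geq 1$ and $\kappa,\eta\in(0,1)$, there are $c,C>0$ and an unbounded set $\mathcal L\subset\mathbb N$ with the following property. Let $L\in\mathcal L$, and let $T$ be sufficiently large in terms of $L$. Suppose that $\theta_1,\dots,\theta_m\in\mathbb T$ satisfy*
$$\|t\theta_i\|\ge T^{-c}\qquad(t\in\Lambda,\ t\le T^3,\ i\le m).$$
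*Then there is a $(T,L,\eta)$-set $E$ such that every $s\in E$ satisfies*
$$\|ts\theta_i\|\ge e^{-C}t^{-\kappa}\qquad(t\in\Lambda,\ t\le T,\ i\le m). \tag{3}$$

*Proof.* Let $n=(n_2,n_3)$ be a pair of integers in $[0,\log T/\log(p_2p_3)]$. Define $s(n)=p_1^{n_1}p_2^{n_2}p_3^{n_3}$, where $n_1\ge0$ is chosen so that $s(n)\in[T,p_1T)$. By multiplicative independence, $\operatorname{dist}(s(n),s(n'))\asymp|n-n'|$.

Consider all obstacles $\sigma\le T^3$ for all the $\theta_i$. Say that $\sigma$ *blocks* $n$ if $\kappa\operatorname{dist}(\sigma,s(n))\le d(\sigma)$. Let $b\geq\kappa^{-1}$ be a large integer. Call an $\ell\times\ell$ square of points $n$ *safe* if none of its points is blocked by an obstacle of depth at least $\ell/b^2$.

Divide a safe square into $b^6$ children of side $\ell'=\ell/b^3$. An unsafe child has a point blocked by an obstacle with depth in $[\ell'/b^2,b\ell')$. All these obstacles lie in a ball of radius $O(\ell)$. If $\ell'$ is large in terms of $b$, then (O2) gives the following bounds.

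- There are $O(mb^5)$ such obstacles of depth less than $\ell'$. Each blocks points in $O(\kappa^{-2})$ children.
- There are $O(mb^3)$ such obstacles of depth at least $\ell'$. Each blocks points in $O(b^2\kappa^{-2})$ children.

So $O(m\kappa^{-2}b^5)$ children are unsafe. Fix $b$ so that this is at most half of them, and so that $b^{3\eta/2}\ge2$. Then fix an integer $\ell_0>b^2$ such that the bounds hold for $\ell'\ge\ell_0$. Put $C=\ell_0/b^2$. From now on we use only the sides $\ell=\ell_0b^{3j}$.

Call a point *good* if it lies in a safe square of side $\ell_0$. A safe square of side $\ell=\ell_0b^{3j}$ contains at least $2^{-j}\ell^2\ge\ell^{2-\eta/2}$ good points.

If $n$ is good, then $s=s(n)$ satisfies (3). Otherwise (O1) gives $ts=t'\sigma$ with $\sigma\le T^3$ and
$$d(\sigma)>C+\kappa\log t+\log t'\ge C+\kappa\operatorname{dist}(\sigma,s),$$
so $n$ is blocked by an obstacle of depth at least $C$.

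Put $c=(b^5\log(p_2p_3))^{-1}$. By hypothesis all depths are at most $c\log T$. The largest available square has side greater than $\log T/(b^3\log(p_2p_3))$, so it is safe. Hence there are safe squares of all smaller sides.

Let $v$ be a large continued fraction denominator of $\beta=\log p_2/\log p_1$, so that $\|j\beta\|>1/(2v)$ for $0<j<v$. Put $L=3v$. For large $T$ there is a safe square of side $\ell\in(v/b^3,v]$. One of its rows, with $n_3$ fixed, contains at least $\ell^{1-\eta/2}\ge L^{1-\eta}$ good points. The corresponding numbers $\log s(n)$ are separated by $(\log p_1)/(2v)\ge1/L$. So the numbers $s(n)$ are $T/L$-separated. ∎

Define the compact sets
$$G(F,\kappa,C)=\{x\in\mathbb T^k:\|t\,a\cdot x\|\ge e^{-C}t^{-\kappa}\text{ for all }t\in\Lambda,\ a\in F\},$$
and put $G(F,\kappa)=\bigcup_CG(F,\kappa,C)$.

**Corollary 3.2.** *Given $F$ and $\kappa,\eta\in(0,1)$, there are $\kappa'\in(0,\kappa)$, $C$ and an unbounded set $\mathcal L$ with the following property. Let $C'>0$, $L\in\mathcal L$ and $T\ge T_1(L,C')$. For any $x,x'\in G(F,\kappa',C')$ there is a $(T,L,\eta)$-set $E$ with $Ex\cup Ex'\subset G(F,\kappa,C)$.*

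*Proof.* Apply Proposition 3.1 with $m=2|F|$ to the numbers $a\cdot x$ and $a\cdot x'$, and put $\kappa'=\min(c,\kappa)/4$. The hypothesis holds for large $T$. The inequality (3) then also holds for $t>T$, because $e^{-C'}(p_1t^2)^{-\kappa'}\ge t^{-\kappa}$. ∎

## 4. Proof of Theorem 2

**Proposition 4.1.** *For every closed $\Sigma$-invariant set $A\subsetneq\mathbb T^k$ there are $F$ and $\kappa\in(0,1)$ with $A\cap G(F,\kappa)=\emptyset$.*

*Proof.* We use induction on $k$. For $k=1$ the induction hypothesis is not needed.

**Step 1: choice of constants.** Fix $y_0\notin A$. Choose a smooth function $f$ on $\mathbb T^k$ with $\hat f\ge0$, $\hat f(0)=1$, and $f(y-y_0)=0$ for $y\in A$. The self-convolution of a narrow even bump will do. Choose $M\geq1$ with $\sum_{|a|>M}\hat f(a)\le1/4$. Put $B=\{a\in\mathbb Z^k:0<|a|\le M\}$ and $\delta=1/(4f(0))$. Integrating the Fourier series of $f$ shows that every probability measure $\mu$ on $A$ satisfies
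$$\operatorname{Re}\int e(a\cdot(y-y_0))\,d\mu(y)<-\delta\quad\text{for some }a\in B. \tag{4}$$

For each proper subspace $W\subset\mathbb Q^k$ spanned by a subset of $B$, let
$$U_W=\{z:\|a\cdot(z-y_0)\|<1/8\text{ for all }a\in B\cap W\}.$$
If $W=0$, then $U_W=\mathbb T^k$. Otherwise a basis of $W\cap\mathbb Z^k$ defines a homomorphism $\mathbb T^k\to\mathbb T^j$ with $j<k$, and $U_W$ is the preimage of a nonempty open set $U'$. Apply the induction hypothesis to $\{y\in\mathbb T^j:\Sigma y\cap U'=\emptyset\}$, and pull the resulting forms back to $\mathbb T^k$.

Doing this for each $W$ gives a nonempty $F$ and $\kappa_0$ such that $\Sigma z$ meets every $U_W$ whenever $z\in G(F,\kappa_0)$.

Put $\eta=1/(16k)$. For $i=0,1,2$ in turn, apply Corollary 3.2 to $(F,\kappa_i,\eta)$, and call the output $(\kappa_{i+1},C_i,\mathcal L_i)$. Put $A_i=A\cap G(F,\kappa_i,C_i)$. By compactness, there is a finite nonempty set $\Phi\subset\Sigma$ such that $\Phi z$ meets every $U_W$ for all $z\in A_0$.

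Choose $C_B\ge1$ so that, whenever an element of $B$ is a linear combination of independent elements of $B$, the absolute values of the coefficients sum to at most $C_B$. Put $\xi=(8C_Bp_1\max\Phi)^{-1}$.

**Step 2: $A_1$ has upper box dimension at most $1/4$.** Suppose not, and fix a large $L\in\mathcal L_0$. There are arbitrarily small $\rho>0$ for which some $x\in A_1$ and some $1/L$-separated set $P\subset[-1,1]^k$ satisfy
$$x+\rho P\subset A_1,\qquad |P|\ge L^{1/4}.$$
Otherwise, for all small $\rho$, every $\rho$-ball of $A_1$ would be covered by at most $L^{1/4}$ balls of $A_1$ of radius $\rho/L$. Iterating this would bound the dimension by $1/4$.

Start with $W=0$ and repeat the following operation as long as possible. If there are $a\in B\setminus W$ and an interval of length $1/L$ containing $a\cdot v$ for at least a proportion $L^{-2\eta}$ of the $v\in P$, keep only those $v$ and replace $W$ by $W+\mathbb Qa$.

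There are at most $k$ operations, so at the end $|P|\ge L^{1/8}$. Replacing $x$ by a point of $x+\rho P$, we may assume $0\in P\subset[-2,2]^k$. Then
$$|a\cdot v|\le C_B/L\qquad(a\in B\cap W,\ v\in P). \tag{5}$$
If $W=\mathbb Q^k$, then (5) and separation give $|P|\le(2C_B+1)^k$. So $W$ is proper when $L$ is large.

Take $\rho$ so small that $T=\xi L/\rho$ exceeds $T_1(L,C_1)$. Corollary 3.2 gives a $(T,L,\eta)$-set $E$ with $Ex\subset A_0$. Hence there are $\phi\in\Phi$ and $E'\subset E$ such that
$$|E'|\ge L^{1-\eta}/|\Phi|,\qquad \phi sx\in U_W\quad(s\in E').$$
The numbers $\tau_s=\phi s\rho$ are $\xi$-separated and lie in $[0,L/(8C_B)]$.

For $a\in B\setminus W$ put $g_a(\tau)=|P|^{-1}\sum_{v\in P}e(\tau\,a\cdot v)$. Since no further operation is possible,
$$\int_{\mathbb R}|g_a(\tau)|^2e^{-\pi\tau^2/L^2}d\tau=\frac{L}{|P|^2}\sum_{v,v'\in P}e^{-\pi L^2(a\cdot(v-v'))^2}\ll L^{1-2\eta}.$$
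The same bound holds for the derivative $g_a'$, since $a\cdot v$ is bounded. We also have $|g(\tau)|^2\ll_\xi\int_\tau^{\tau+\xi}(|g|^2+|g'|^2)$ for smooth $g$. Therefore
$$\sum_{s\in E'}\ \sum_{a\in B\setminus W}|g_a(\tau_s)|^2\ll L^{1-2\eta},$$
with a constant independent of $L$ and $\rho$. For large $L$, some $s\in E'$ thus has $|g_a(\tau_s)|\le\delta$ for all $a\in B\setminus W$.

Let $\mu$ be the distribution of $y=\phi sx+\tau_sv\in A$, with $v$ uniform in $P$. For $a\in B\setminus W$, the integral in (4) has modulus at most $\delta$. For $a\in B\cap W$, (5) gives $\|a\cdot(y-y_0)\|\le1/4$, so the integral has nonnegative real part. This contradicts (4).

**Step 3: $A_2$ is finite.** Otherwise it contains pairs $x,x+v$ with $v\in\mathbb R^k\setminus\{0\}$ arbitrarily small. Given $L\in\mathcal L_1$, apply Corollary 3.2 to such a pair with $T=1/(4p_1|v|)$. The points $sv$, $s\in E$, lie in $A_1-A_1$ and are $1/(4p_1L)$-separated. So $A_1-A_1$ has upper box dimension at least $1-\eta>1/2$. This contradicts Step 2.

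**Step 4: conclusion.** Let $n\geq1$ annihilate all torsion points of $A_2$. Suppose $x\in A\cap G(F,\kappa_3)$. By Corollary 3.2 and Step 3, there are distinct $s,s'\in\Sigma$ with $sx=s'x\in A_2$. Then $x$ is a torsion point, and $nsx=0$. Hence $A$ is disjoint from $G(F\cup\{(n,0,\dots,0)\},\kappa_3)$. ∎

*Proof of Theorem 2.* Choose finitely many open balls $U$ such that every $\varepsilon$-ball contains one of them. It suffices to treat each set $A=\{x:\Sigma x\cap U=\emptyset\}$. Take $F,\kappa$ from Proposition 4.1, and then $c,C$ from Proposition 3.1 with $m=|F|$ and $\eta=1/2$.

Suppose that $x_j\in A$ and $T_j\to\infty$ satisfy $\|t\,a\cdot x_j\|\ge T_j^{-c}$ for all $a\in F$ and all $t\in\Lambda$ with $t\le T_j^3$. By (3), suitable points $s_jx_j\in A$ accumulate at a point of $G(F,\kappa,C)$. This is impossible, so (1) holds with exponent $c/3$. ∎

*Proof of the Corollary.* (a) Ridout's theorem [R] gives $\|t\theta\|\gg_{\theta,\epsilon}t^{-\epsilon}$ for $t\in\Lambda$, when $\theta$ is a real algebraic irrational and $\epsilon>0$. So (1) fails for large $T$.

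(b) If $x$ has order coprime to $Q$, then (1) for large $T$ forces $a\cdot x=0$.

(c) Suppose the support of the measure $\mu$ is proper. It is invariant, so (1) holds uniformly on it. Multiply the $t$ in (1) by the elements of $\Lambda\cap[1,T^{c/2}]$. This shows that, for every $x$ in the support, $\min_{a\in F}\|s\,a\cdot x\|<T^{-c/2}$ for a proportion at least $c'>0$ of the $s\in\Lambda\cap[1,T^{1+c}]$. Integrating and letting $T\to\infty$ gives $\mu(\bigcup_F\ker a)\ge c'$, a contradiction. ∎

## 5. Proof of Theorem 3(i)

### Coordinates

Let $\mathbb Z_q=\varprojlim\mathbb Z/q^n\mathbb Z$ and $\mathbb Q_q=\mathbb Z_q[1/q]$, with $|y|=\inf\{q^{-n}:y\in q^n\mathbb Z_q\}$. Then
$$X=(\mathbb R\times\mathbb Q_{q_1}\times\dots\times\mathbb Q_{q_r})/\mathbb Z[1/Q].$$
For $w=(w_0,\dots,w_r)$ put $|w|=\max|w_i|$. Nonzero elements of $\mathbb Z[1/Q]$ have norm at least 1. For $y\in X$, let $\|y\|$ be the least norm of a lift of $y$.

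Every $y\in X$ has a unique lift in $[0,1)\times\prod\mathbb Z_{q_i}$. Its real coordinate defines a $\Lambda$-equivariant homomorphism $\pi:X\to\mathbb T$, which we also apply coordinatewise. Multiplication by $Q$ contracts $\ker\pi$.

For $\gamma=\prod q_i^{n_i}$ put $\lambda_0(\gamma)=\log\gamma$ and $\lambda_i(\gamma)=-n_i\log q_i$. Then $|(\gamma w)_i|=e^{\lambda_i(\gamma)}|w_i|$. We use $\lambda$ to identify $\Gamma$ with a lattice in
$$\mathfrak a=\Big\{t\in\mathbb R^{r+1}:\sum t_i=0\Big\}.$$

The set $\pi(Y)$ is proper. Otherwise, for any $z\in X^k$ we could choose $y_n\in Y$ with $\pi(y_n)=\pi(Q^{-n}z)$, and then $Q^ny_n\to z$. So Theorem 2, with $\Sigma=\Lambda$, gives one set $F$ for all points of $\pi(Y)$. Fix $x\in Y$. Constants below may depend on $Y$ and $F$, but not on $x$.

### Simplices

Given $a\in F$ and a lift $w$ of $a\cdot x$, put $b_i=-\log|w_i|\in\mathbb R\cup\{\infty\}$. The associated *simplex* is $\{t\in\mathfrak a:t_i<b_i\text{ for all }i\}$. Its *size* is $z=\sum b_i$, and the *depth* of a point $t$ in it is $\min_i(b_i-t_i)$. The depth of a lattice point $\gamma$ equals $-\log|\gamma w|$.

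If $0<z<\infty$, the simplex has diameter at most $z$ and maximal depth $z/(r+1)$. We need three facts.

**(S1)** For $K\geq1$ and large $\rho$, only $O(K^r)$ simplices of size at least $\rho$ meet a given ball of radius $K\rho$.

Indeed, suppose $w,w'$ lift the same $a\cdot x$ and $|\gamma w|,|\gamma w'|<1$. Then $\gamma(w-w')$ is an integer multiple of $Q$ of absolute value less than 2, so $w=w'$. Thus each lattice point lies in at most $|F|$ simplices. On the other hand, each simplex in question contains $\gg\rho^r$ lattice points of the concentric ball of radius $(K+1)\rho$.

**(S2)** If $N$ simplices of size at most $R$ meet a ball of radius $(r+3)R$, their sizes sum to at most $O(R)+O_N(1)$.

We may treat each $a\in F$ separately, discard simplices of bounded size, and translate the ball to within $O(1)$ of the origin. The $j$-th simplex, with lift $w^{(j)}$ and size $z_j$, contains a lattice point $\gamma_j$ of depth $d_j\ge z_j/(r+1)-O(1)$.

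Choose $n=O(R)$ such that all $s_j=Q^n\gamma_j$ lie in $\Lambda$. Let $\tilde w\in[0,1)\times\prod\mathbb Z_{q_i}$ lift $Q^{-n}a\cdot x$. Then $u_j=s_j\tilde w-\gamma_jw^{(j)}$ is an integer, and $|s_j\tilde w_0-u_j|\le e^{-d_j}$. The fractions $u_j/s_j=\tilde w-Q^{-n}w^{(j)}$ are distinct. Lemma 2.1 applies with $D=O(R)$.

**(S3)** There is $c_0>0$ such that every ball of large radius $\rho$ contains a point of depth at least $c_0\rho$ in some simplex.

Apply (1) to $\pi(\gamma x)$, with $\gamma$ a lattice point nearest the centre. Then $t\gamma\,a\cdot x$ has a lift with $|w_0|<T^{-c}$ and $|w_i|\le1$ for $i\geq1$. Multiplying by a power of $Q$ comparable to $T^{c/2}$ gives depth $\gg\log T$, at distance $O(\log T)$ from $\gamma$.

### Counting

Fix $h>0$. Let $\mathcal E$ be the set of lattice points of depth at most $h$ in every simplex. Equivalently, $\|\gamma\,a\cdot x\|\ge e^{-h}$ for all $a\in F$. We must show that a ball of radius $R\geq 1$ contains $O_h(R^\alpha)$ points of $\mathcal E$, with $\alpha<1$ independent of $h$.

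Put $c_1=c_0/(r+1)$ and let $K\ge2$. Call a ball $B(t,\rho)$ *quiet* if no simplex with size in $[c_1\rho/K,\rho)$ meets $B(t,(r+2)\rho)$.

*Claim. If $\rho$ is large in terms of $K$ and $h$, a $\rho/K$-separated subset of $\mathcal E$ in a quiet ball $B(t,\rho)$ has at most $C_1$ points. The constant $C_1$ is independent of $K$ and $h$.*

Call a simplex *large* if it has size at least $\rho$ and meets $B(t,(r+2)\rho)$. By (S1) there are $O(1)$ large simplices. For each $p\in\mathcal E\cap B(t,\rho)$ and each large simplex, choose an index $i$ with $p_i\ge b_i-h$. There are $O(1)$ possible lists of choices.

Suppose that $p,p'$ have the same list and $|p-p'|\ge\rho/K$. Every point of
$$V=\{t'\in\mathfrak a:t_i'\ge\min(p_i,p_i')\text{ for all }i\}$$
has depth at most $h$ in every large simplex. Put $\sigma=\frac12\sum|p_i-p_i'|$, so that $\rho/K\le\sigma\le(r+1)\rho$. The set $V$ lies in $B(p,\sigma)\subset B(t,(r+2)\rho)$ and contains a ball of radius $\sigma/(r+1)$.

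By (S3), $V$ contains a point of depth at least $c_1\rho/K>h$ in some simplex. Quietness forces that simplex to be large, a contradiction. This proves the claim.

Fix $K\ge\max(2,2C_1)$. Take a ball of radius $R$, and put $\rho_j=RK^{-j}$. Let $N_j$ be a maximal $\rho_j$-separated set of points of $\mathcal E$ in this ball. Let $m_j$ count the $t\in N_j$ for which $B(t,\rho_j)$ is not quiet. Fix $J$, and let $R$ be large in terms of $J$ and $h$. The claim gives
$$|N_{j+1}|\le C_1|N_j|+O_K(m_j)\qquad(0\le j<J).$$

A simplex of size $z$ spoils quietness for $O(1)$ points of $N_j$, and only when $z<\rho_j\le Kz/c_1$. By (S1), the number of simplices involved for $j<J$ is bounded in terms of $K$ and $J$. So (S2) gives $\sum_{j<J}m_j\rho_j\ll_KR$.

The numbers $\nu_j=|N_j|K^{-j}$ satisfy $\nu_0=O(1)$ and $\nu_{j+1}\le\nu_j/2+O_K(m_j\rho_j/R)$. Hence $\sum_{j\le J}\nu_j\le C_2$, with $C_2$ independent of $J$ and $h$.

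Fix $J\ge\max(2,2C_2)$. Then $\nu_j\le1/2$ for some $1\le j\le J$. So the points of $\mathcal E$ in our ball are covered by at most $K^j/2$ balls of radius $RK^{-j}$. Define $\alpha\in(0,1)$ by $K^{J(1-\alpha)}=2$. Since $K^j/2\le K^{j\alpha}$, iterating this covering down to bounded radii gives the bound $O_h(R^\alpha)$. ∎

## 6. The case $k<r$

Let $D_0$ be the covering radius of the lattice $\Gamma$ in $\mathfrak a$.

**Lemma 6.1.** *Let $k<r$. For every $F$ there are $F'$ and $\delta>0$ with the following property. Let $x\in X^k$, and let $\Delta=\{t\in\mathfrak a:t_i\le N_i\text{ for all }i\}$, where $\sum N_i>0$. Suppose that $\min_{a\in F}\|\gamma\,a\cdot x\|<\delta$ for every $\gamma$ within $D_0$ of $\partial\Delta$. Then for some $a\in F'$, the point $a\cdot x$ has a lift $w$ with $|w_i|\le e^{-N_i}$ for all $i$.*

*Proof.* For each nonzero subspace $W$ spanned by elements of $F$, choose $a_W\neq0$ lying in the integer span of every subset of $F$ that spans $W$. Let $F'$ consist of these vectors. Put $H=e^{2D_0+1}$ and $\delta_j=H^{j-1}\delta$, and define
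$$W_j(\gamma)=\operatorname{span}\{a\in F:\|\gamma\,a\cdot x\|<\delta_j\}.$$

For $\gamma$ within $D_0$ of $\partial\Delta$, let its *type* be the largest $j\in\{1,\dots,k\}$ with $\dim W_j(\gamma)\ge j$. Then $W_j(\gamma)=W_{j+1}(\gamma)$, and this space $W(\gamma)$ has dimension $j$. The point $a_{W(\gamma)}\cdot x$ has a lift $w(\gamma)$ with $|\gamma w(\gamma)|\le C_F\delta_k$, where $C_F$ depends only on $F$. Choose $\delta$ so that $HC_F\delta_k<1/2$.

Suppose that $\gamma,\gamma'$ have the same type $j$ and are within $2D_0+1$ of each other. Then $W_j(\gamma)\subset W_{j+1}(\gamma')$, so $W(\gamma)=W(\gamma')$. Also $|\gamma'(w(\gamma)-w(\gamma'))|<1$. Hence
$$w(\gamma)=w(\gamma'). \tag{6}$$

Assume that the conclusion fails. Triangulate $\Delta$ with mesh at most 1. For each boundary vertex choose a lattice point $\gamma$ within $D_0$ of it, and label the vertex with the least $i$ such that $|w_i(\gamma)|>e^{-N_i}$. Then $\lambda_i(\gamma)<N_i-D_0$, so the vertex is not on the facet $t_i=N_i$. Label all interior vertices $0$.

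By Sperner's lemma, some cell carries all the labels $0,\dots,r$. Its vertices labelled $1,\dots,r$ lie on the boundary. Since $k<r$, two of their lattice points have the same type. By (6) they have the same label, a contradiction. ∎

*Proof of Theorem 3(ii).* Take $F$ from part (i), and $F',\delta$ from Lemma 6.1. Let $x\in Y$. Each lattice point violating the hypothesis of the lemma is within $D_0$ of $\{\max_i t_i=N\}$ only for $N$ in an interval of length $2D_0$. For $N\in[R,2R]$, only $O(R^\alpha)$ such points are relevant. So the lemma applies with $N_0=\dots=N_r=N$ for arbitrarily large $N$. It follows that
$$Y\subset\bigcup_{a\in F'}\ker a. \tag{7}$$

After a change of coordinates in $\mathrm{GL}_k(\mathbb Z)$, each $\ker a$ has the form $X[n]\times X^{k-1}$, where $X[n]$ is the finite group of $n$-torsion points. This group is fixed pointwise by $q_1^m,\dots,q_r^m$ for some $m\geq1$, and these powers define the same solenoid. Induction on $k$, applied to the slices of $Y$, finishes the proof. ∎

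*Proof of Theorem 1 for $r\ge k+1$.* The case $k=1$ is Furstenberg's theorem, so assume $r\ge3$. Suppose $A=\overline{\Lambda x}\neq\mathbb T^k$. By (7), the closed invariant set
$$Y=\{y\in X^k:\pi(\Gamma y)\subset A\}$$
lies in $\bigcup_{a\in F}\ker a$ for some $F$. Take $F',\delta$ from Lemma 6.1 for this $F$, and choose $\hat x\in X^k$ with $\pi(\hat x)=x$.

Every limit of points $s_j\hat x$ with $s_j\in Q^j\Lambda$ lies in $Y$. So there is $m$ such that $\min_{a\in F}\|s\,a\cdot\hat x\|<\delta$ for all $s\in Q^m\Lambda$. The lemma therefore applies to $\hat x$ with $N_i=-m\log q_i-D_0$ for $i\ge1$, and with $N_0$ arbitrarily large.

For a suitable $m'$ independent of $N_0$, it gives $a\in F'$ with
$$\|Q^{m'}a\cdot x\|\le Q^{m'}e^{-N_0}.$$
Letting $N_0\to\infty$ shows that $x$ is not totally irrational. ∎

## 7. The case $k\ge r$

We complete the proof of Theorem 1. It suffices to treat $k=r$, since we can append generic coordinates. For $r=1$ take $x=\sum_n q_1^{-n!}$. Let $r\ge2$, and identify $\mathbb T^r$ with
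$$H=\{x\in\mathbb T^{r+1}:x_0+\dots+x_r=0\}.$$

The closure of the powers of $q_i$ in $\prod_{p\mid Q/q_i}\mathbb Z_p^\times$ is an open subgroup. Choose $m\geq1$ such that, for each $i$, it contains all units congruent to 1 modulo $(Q/q_i)^m$. Put $C=Q^m$, $\delta=1/(4r+8)$ and $M=(C/\delta)!$. The open set
$$V=\{y\in H:\min_j\|y_j\|<\delta\ \text{ or }\ \max_j\|My_j\|<\delta\}$$
has closure of Haar measure at most $1/2$.

Call $x\in H$ *admissible* if $\Lambda x\subset V$ and, after a permutation of the coordinates,
$$x_i=u_i/q_i^{m_i},\qquad m_i\ge1,\qquad\gcd(u_i,q_i)=1\qquad(1\le i\le r).$$
The point with $x_i=1/q_i$ for $i\geq1$ is admissible, since its order divides $M$.

*Claim. For $x$ as displayed and each $i\ge1$, there are arbitrarily small $\epsilon>0$ for which $x'=x+\epsilon(\mathbf e_0-\mathbf e_i)$ is admissible.*

Take $i=1$. Write $x_2+\dots+x_r=u/D$, where $D=\prod_{i\ge2}q_i^{m_i}$ and $\gcd(u,D)=1$. Choose an integer $v\in[1,C]$ with $v\equiv u\pmod{(Q/q_1)^m}$ and $v\equiv1\pmod{q_1}$. By the choice of $m$, there are arbitrarily large $N$ with $q_1^Nu\equiv v\pmod D$. Put $s^*=q_1^ND$ and $\epsilon=v/s^*$. Then
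$$x_0'=-x_1-\frac{(q_1^Nu-v)/D}{q_1^N}$$
has exact denominator $q_1^N$ when $N>m_1$. So $x'$ has the required form, with coordinates 0 and 1 exchanged. It remains to check that $sx'\in V$ for all $s\in\Lambda$.

- If $s\nmid s^*$, then a coordinate of $sx'$ vanishes.
- If $q_1^{m_1}\mid s$ and $s\mid s^*$, put $t=s^*/s$. Then $\|sx_1'\|\le C/t$ and $tsx'=0$. Either $C/t<\delta$ or $t\mid M$, so $sx'\in V$.
- The remaining $s$ divide $q_1^{m_1}D$. For these finitely many $s$ we have $sx'\to sx\in V$ as $N\to\infty$.

This proves the claim.

Let $Z$ be the closure of the set of admissible points. The vectors $\mathbf e_0-\mathbf e_i$ span the tangent space of $H$. By the claim, the kernel of each nontrivial character is therefore nowhere dense in $Z$. Baire's theorem gives a totally irrational $x\in Z$. Its orbit lies in $\overline V\ne H$. ∎

## 8. Proof of Theorem 4

We use the coordinates of §5. For $b\in(\mathbb R\cup\{\infty\})^{r+1}$, let $N(b)\subset X$ be the image of $\{w:|w_i|\le e^{-b_i}\text{ for all }i\}$. If $y\in N(b)$, then
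$$\|\gamma y\|\le\exp\max_i(\lambda_i(\gamma)-b_i).$$
Since $N(\lambda(\gamma))=\gamma^{-1}N(0)=X$, there is $C_0$ such that $N(b)=X$ whenever $\sum b_i\le-C_0$. Splitting coordinates gives the following.

**Gluing.** If $\sum_i\min(b_i,b_i')\le-C_0$, then for all $y,y'\in X$ there is $z\in(y+N(b))\cap(y'+N(b'))$. We say that $z$ glues $y$ at $b$ to $y'$ at $b'$.

In particular, the image $L_i\subset X$ of each coordinate axis is dense.

Put $p=\lambda(Q)$; none of its coordinates is zero. Adding a scalar to a vector means adding it to every coordinate, and $\vee$ denotes the coordinatewise maximum. For $y\in X$ we construct three kinds of sequences $z_n$, each satisfying $z_n\to y$ and $Q^nz_n\to y$. The constants in these constructions do not depend on $y$.

**(A)** Since $\sum\min(0,p_i)<0$, for a small $\epsilon>0$ and large $n$ we can glue $y$ at $n(0+2\epsilon)$ to $Q^{-n}y$ at $n(p+2\epsilon)$. Then $\gamma z_n$ and $\gamma Q^nz_n$ are within $e^{-\epsilon n}$ of $\gamma y$ whenever $|\lambda(\gamma)|\le\epsilon n$.

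**(B)** Let $t\in\mathfrak a\setminus\{0,p\}$. Some $i$ has $t_i<\max(0,p_i)$. Write $\{0,p\}=\{h,h'\}$ with $h_i>h_i'$, and put $y_0=y$ and $y_p=Q^{-n}y$. We have
$$\sum_j\min(t_j,h_j')<0,\qquad\sum_j\min(h_j,t_j\vee h_j')<0.$$
So for a small $\epsilon_t>0$ we can first glue $0$ at $n(t+2\epsilon_t)$ to $y_{h'}$ at $n(h'+2\epsilon_t)$. We then glue the result at $n((t\vee h')+2\epsilon_t)$ to $y_h$ at $n(h+2\epsilon_t)$. Now $\gamma z_n\to0$ uniformly for $|\lambda(\gamma)-nt|\le\epsilon_tn$.

**(C)** Fix $i\in\{0,\dots,r\}$. Let $b_i'=-(D-1)n$ and $b_j'=\infty$ for $j\ne i$, where $D$ is a large constant. Glue the result of (A) at $n((0\vee p)+2\epsilon)$ to $0$ at $b'$. Then $z_n\in L_i$, and $\gamma z_n\to0$ uniformly for $\lambda_i(\gamma)\le-Dn$.

Remove the open $\epsilon$-balls about $0$ and $p$ from the compact set $\{t\in\mathfrak a:\min_i t_i\ge-D\}$. Cover the remainder by finitely many balls $B(t,\epsilon_t)$, say $\ell$ of them. Put $k=2(r+1)+\ell$.

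A *team* for $x\in X^k$ is a list of $r+1$ distinct coordinates lying in $L_0,\dots,L_r$ respectively. As in [LW, §6], the minimum of $\|\gamma x_j\|$ over a team tends to 0 as $\gamma$ leaves finite sets, because $\min_i\lambda_i(\gamma)\to-\infty$. Let $\mathcal C$ be the set of $x$ that have a team and satisfy
$$\sup_{\gamma\in\Gamma}\min_j\|\gamma x_j\|<1/4. \tag{8}$$
It contains $0$. No point of $Z=\overline{\mathcal C}$ has a dense orbit.

Let $x\in\mathcal C$. Apply (A) to the coordinates of a team. Apply (C) to $r+1$ other coordinates, one for each $i$. Apply (B) to the remaining coordinates, one for each ball of the cover. This gives points $x^{(n)}$, each with a team, such that $x^{(n)}\to x$ and $Q^nx^{(n)}\to x$.

These points satisfy (8) for large $n$. If $\lambda(\gamma)/n$ is not within $\epsilon$ of $0$ or $p$, use (B) or (C). Otherwise $\gamma$ equals $\gamma'$ or $\gamma'Q^n$, with $|\lambda(\gamma')|\le\epsilon n$. For $\gamma'$ outside a fixed finite set, (A) gives a coordinate of norm at most $1/8+e^{-\epsilon n}$. For $\gamma'$ in that finite set, use $\gamma x^{(n)}\to\gamma'x$.

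It follows that the points with $\liminf_n\|Q^nx-x\|=0$ form a residual subset of $Z$.

Next, small changes to coordinates outside a team preserve membership in $\mathcal C$. Since the $L_i$ are dense, such changes can create a second, disjoint team. After that, any single coordinate may be changed slightly. As $X$ is connected, the kernel of each nontrivial character of $X^k$ is therefore nowhere dense in $Z$.

By Baire's theorem, some $x\in Z$ is recurrent under $Q$ and lies in no such kernel. Suppose that a coset of a proper closed subgroup had nonempty interior in $\overline{\Gamma x}$. It would contain both $\gamma x$ and $\gamma Q^nx$ for some $\gamma$ and some $n\ge1$. A nontrivial character would then annihilate $\gamma(Q^n-1)x$. Multiplication by $\gamma(Q^n-1)$ is surjective, so a nontrivial character would annihilate $x$, a contradiction.

Thus all such cosets are nowhere dense in $\overline{\Gamma x}$, and Baire's theorem finishes the proof. ∎
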